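\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\smallskip}

\newcommand{\p}{\partial}
\newcommand{\de}{\delta}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}

\title{Two theorems of Stafford for simple Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a simple left Noetherian ring of finite Krull dimension whose
center is infinite, for instance of characteristic $0$. We prove that every
left ideal of $A$ has two generators and that every finitely generated
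torsion $A$-module is cyclic. For the Weyl algebra $A_n$, with $n$ fixed, we
compute such generators in deterministic polynomial time by linear algebra.
The multipliers we find have degree linear in the degree of the input, and
for ideals this is optimal up to a constant factor.
\end{abstract}

\section{Introduction}

Let $A_n=k\langle x_1,\dots,x_n,\p_1,\dots,\p_n\rangle$ be the Weyl algebra
over a field $k$ of characteristic $0$. Stafford \cite{stafford} showed that
two elements suffice to generate any left ideal of $A_n$, and that one
element suffices for any holonomic module. Leykin \cite{leykin} turned both
proofs into algorithms based on Gr\"obner bases. Stafford also conjectured
that all finitely generated torsion $A_n$-modules are cyclic. This was
recently proved by Albert, Moser and Philipp \cite{amp}.

It has been conjectured that the theorem on ideals holds in every simple
Noetherian ring; see \cite{caro}. The general bound, again due to Stafford
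\cite{faithful}, is $d+1$ generators for a simple ring of Krull dimension
$d$. The bounds independent of $d$ that we know of concern special classes
of rings, such as rings of differential operators and filtered algebras
\cite{stafford,coutinho,caro,quadrat,amp}. The survey \cite{bellamy}
describes the history.

We show that no special structure is needed. {\bf Over a simple left
Noetherian ring with infinite center and finite Krull dimension, every
finitely generated torsion module is cyclic and every left ideal is generated
by two elements} (Theorems \ref{tCyclic} and \ref{tTwo}). The proof is
elementary, and it allows the Krull dimension of the ring to be $\omega$ as
well. It does not reach rings with finite center or with Krull dimension
above $\omega$, so the conjecture in its full generality is not settled here.

\smallskip
A second argument makes the case of $A_n$ quantitative. Let
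$a_0\neq0,a_1,\dots,a_m$ have degree at most $\de$. Then {\bf the left ideal
they generate is generated by $a_0$ and one combination
$f_1a_1+\dots+f_ma_m$ with $\deg f_i\le 2n4^n\de$, which for fixed $n$ can
be found in polynomial time}. The bound does not depend on $m$, and it cannot
be lowered below $\de/3$. The same algorithm finds a cyclic generator of a
torsion module (Theorem \ref{tAlg}). It computes nothing but ranks of
matrices over $k$.

The last section compares these results with earlier ones and explains
where the hypotheses are used.

\section{Notation Table}

Rings have an identity, and modules are left modules. The following symbols
are used throughout.
\begin{eqnarray*}
A &\hbox{is}& \hbox{a simple ring},\\
k &\hbox{is}& \hbox{the center of $A$, assumed to be an infinite field},\\
A_n &=& k\langle x_1,\dots,x_n,\p_1,\dots,\p_n\rangle,
   \hbox{ where $n\ge1$ and ${\rm char}\,k=0$},\\
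\ann(X) &=& \{r\in A \mid rX=0\},\\
\Kdim M &\hbox{is}& \hbox{the Krull dimension of the module $M$},\\
\omega &\hbox{is}& \hbox{the first infinite ordinal},\\
B_j &\hbox{is}& \hbox{the space of elements of $A_n$ of total degree at most $j$},\\
\beta(j) &=& \dim_k B_j=\textstyle\binom{j+2n}{2n}.
\end{eqnarray*}
A product of two sets, such as $AX$ or $B_iB_j$, means the set of finite sums
of products of their elements.

\section{Preliminaries}

This section collects the standard facts that we need.

\subsection{Torsion modules}\label{sTorsion}

A submodule is \emph{essential} if it has nonzero intersection with every
nonzero submodule. We call an $A$-module $M$ \emph{torsion} if $\ann(u)$ is an
essential left ideal for every $u\in M$. (Such modules are also called
singular.) Over a left Ore domain such as $A_n$, this just says that
$\ann(u)\ne0$ for every $u$. Submodules and quotients of torsion modules are
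torsion, and so is the quotient of any module by an essential submodule.

Two observations drive the next section. Let $M$ be torsion and let
$0\ne c\in A$. First, the annihilator of a finite-dimensional $k$-subspace
$V\subset M$ is a finite intersection of essential left ideals. It is
therefore essential and meets $Ac$, so
\begin{equation}\label{eKill}
\hbox{there is $r\in A$ with $rc\neq0$ and $rcV=0$.}
\end{equation}
Second, because $A$ is simple,
\begin{equation}\label{eSimple}
AcM=AcAM=M .
\end{equation}

When $A$ is left Noetherian we also use the following parts of Goldie's
theory \cite[Section 2.3]{mr}. Recall that an element is \emph{regular} if it
is neither a left nor a right zero divisor.
\begin{enumerate}
\item[(G1)] A left ideal of $A$ is essential if and only if it contains a
regular element.
\item[(G2)] An element $a\in A$ with $\ann(a)=0$ is regular.
\item[(G3)] The ring $A$ is a subring of a simple Artinian ring. Hence it has
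the descending chain condition on left annihilators.
\end{enumerate}

\subsection{Krull dimension}

We use Krull dimension in the sense of Gabriel and Rentschler
\cite[Chapter 6]{mr}. The zero module, and no other, has dimension $-1$. For
an ordinal $\alpha$, one has $\Kdim M\le\alpha$ if in each descending chain of
submodules of $M$ all but finitely many factors have dimension less than
$\alpha$. Every Noetherian module has a Krull dimension. Submodules and
quotients of a finite direct sum $M^p$ have dimension at most $\Kdim M$.
The dimension of $A$ is its dimension as a left module.

\begin{lemma}\label{lEndo}
Let $\varphi$ be an endomorphism of a nonzero Noetherian $A$-module $P$.
\begin{enumerate}
\item The map $\varphi-\lambda$ is injective for all but finitely many
$\lambda\in k$.
\item If $\varphi$ is injective, then $\Kdim P/\varphi P<\Kdim P$.
\end{enumerate}
\end{lemma}
\begin{proof}
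The eigenspaces $\ker(\varphi-\lambda)$ are submodules and their sum is
direct, so only finitely many of them are nonzero. If $\varphi$ is injective,
then every factor of the chain
$P\supset\varphi P\supset\varphi^2P\supset\cdots$ is isomorphic to
$P/\varphi P$, and the definition of $\Kdim P$ gives the second claim.
\end{proof}

\subsection{Simplicity of $A_n$ with degrees}

The usual proof that $A_n$ is simple (see \cite[Section 3.1]{leykin})
comes with a degree bound.

\begin{lemma}\label{lComm}
If $0\ne r\in B_j$, then $1\in B_j\,r\,B_j$.
\end{lemma}
\begin{proof}
We use induction on $j$. The claim is clear if $r$ is a scalar. Otherwise,
recall that commutators with the generators act on the standard form of $r$,
up to sign, as formal partial derivatives. Since ${\rm char}\,k=0$, some
generator $z$ gives $0\neq zr-rz\in B_{j-1}$. Then
$1\in B_{j-1}(zr-rz)B_{j-1}\subset B_jrB_j$.
\end{proof}

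\subsection{Raising the rank of a matrix}

The next lemma goes back to Flanders \cite{flanders}.

\begin{lemma}\label{lRank}
Let $S,T\colon U\to E$ be linear maps of finite-dimensional $k$-spaces, and
let $\rho=\rank S$. If $T(\ker S)\not\subset\im S$, then
$\rank(S+\lambda T)>\rho$ for all but at most $\rho$ nonzero $\lambda\in k$.
\end{lemma}
\begin{proof}
Choose $u_0\in\ker S$ with $Tu_0\notin\im S$, and choose $u_1,\dots,u_\rho$
such that $Su_1,\dots,Su_\rho$ is a basis of $\im S$. The vectors
$$Tu_0,\ (S+\lambda T)u_1,\ \dots,\ (S+\lambda T)u_\rho$$
are independent for $\lambda=0$. So some maximal minor of their matrix is a
nonzero polynomial in $\lambda$, of degree at most $\rho$. For $\lambda\ne0$
all these vectors lie in $\im(S+\lambda T)$, because
$Tu_0=\lambda^{-1}(S+\lambda T)u_0$.
\end{proof}

\section{Torsion modules are cyclic}\label{sCyclic}

In this section $A$ is any simple ring with infinite center $k$, and $M$ is a
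Noetherian torsion $A$-module. The ring itself need not be Noetherian.

\begin{theorem}\label{tCyclic}
If $\Kdim M$ is finite, then $M$ is cyclic. More precisely, for every
$u\in M$ and every $0\neq c\in A$ there is $v\in M$ such that $M=A(u+cv)$.
\end{theorem}

We first find a finite-dimensional space of candidates for $v$ that can lower
the Krull dimension of \emph{any} nonzero quotient of $M$. Being
finite-dimensional, this space has a nonzero annihilator. That will allow us
to use several such spaces at once, with a single generator.

\begin{lemma}\label{lTriangular}
Let $0\ne c\in A$. There are $b_1,\dots,b_p\in M$ and $r_1,\dots,r_p\in A$
such that
$$ r_jcb_i=0 \ \hbox{ for } i<j,
\qquad M=Ar_1cb_1+\dots+Ar_pcb_p. $$
\end{lemma}
\begin{proof}
Suppose that $b_i$ and $r_i$ have been chosen for $i<j$, and that
$M_{j-1}=\sum_{i<j}Ar_icb_i$ is not all of $M$. By (\ref{eKill}) there is
$r_j$ such that $r_jc$ is nonzero and annihilates $b_1,\dots,b_{j-1}$. By
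(\ref{eSimple}), applied to $r_jc$, there is $b_j\in M$ with
$r_jcb_j\notin M_{j-1}$. Thus $M_j\supsetneq M_{j-1}$. The process stops
because $M$ is Noetherian.
\end{proof}

In the next lemma it is important that $V$ depends on neither $N$ nor $u$.

\begin{lemma}\label{lDrop}
Let $0\ne c\in A$. There is a finite-dimensional $k$-subspace $V\subset M$
with the following property. For every proper submodule $N\subset M$ and
every $u\in M$, there is $v\in V$ such that
$$\Kdim M/\bigl(N+A(u+cv)\bigr)<\Kdim M/N .$$
\end{lemma}
\begin{proof}
Let $V$ be the span of the elements $b_1,\dots,b_p$ of Lemma
\ref{lTriangular}. Given $N$ and $u$, put $\bar M=M/N$, and denote elements of
$M$ and their images in $\bar M$ by the same letters. Let $t$ be a central
indeterminate, and set
\begin{eqnarray*}
y(t)&=&t^p\,cb_1+t^{p-1}\,cb_2+\dots+t\,cb_p+u\ \in\ \bar M[t],\\
P&=&\bar M[t]\,/\,A[t]\,y(t).
\end{eqnarray*}

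{\bf Claim.} {\em As an $A$-module, $P$ is a quotient of $\bar M^p$.}

The element $r_j$ annihilates the first $j-1$ coefficients of $y(t)$, so
$$ r_j\,y(t)=t^{p+1-j}\,r_jcb_j+(\hbox{terms of lower degree in $t$}).$$
Let $e\ge p$. Multiplying by $t^{e-(p+1-j)}$, we see that $t^e\,r_jcb_j$ is
congruent modulo $A[t]y(t)$ to a polynomial of degree less than $e$. The
elements $r_jcb_j$ generate $\bar M$, so the same is true of every element of
$t^e\bar M$. By induction on the degree,
$\bar M\oplus t\bar M\oplus\dots\oplus t^{p-1}\bar M$ maps onto $P$. This
proves the claim.

Hence $P$ is a Noetherian $A$-module with $\Kdim P\le\Kdim\bar M$, and
multiplication by $t$ is an endomorphism of it. For $\lambda\in k$,
evaluation at $t=\lambda$ gives
$$ P/(t-\lambda)P\ \cong\ \bar M/Ay(\lambda). $$
Here $y(\lambda)=u+cv$ with $v=\sum_j\lambda^{p+1-j}b_j\in V$.

If $P=0$, then any $\lambda$ will do, since $\bar M\neq0$. Otherwise, as $k$
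is infinite, Lemma \ref{lEndo} provides $\lambda$ for which $t-\lambda$ is
injective on $P$. By the same lemma,
$\Kdim P/(t-\lambda)P<\Kdim P\le\Kdim\bar M$.
\end{proof}

\begin{proposition}\label{pMany}
Let $u\in M$, $0\ne c\in A$ and $s\ge1$. There are $v\in M$ and submodules
$$0=N_{s+1}\subset N_s\subset\dots\subset N_1\subset A(u+cv)$$
such that, for each $l=1,\dots,s$, either $N_{l+1}=M$ or
$\Kdim M/N_l<\Kdim M/N_{l+1}$.
\end{proposition}
\begin{proof}
First we choose $h_l\in A$ and finite-dimensional subspaces $V_l\subset M$
for $l=1,\dots,s$, in this order. Given $V_1,\dots,V_{l-1}$, use
(\ref{eKill}) to find $h_l$ with
\begin{equation}\label{eH}
h_lc\ne0,\qquad h_lc\,(V_1+\dots+V_{l-1})=0.
\end{equation}
Then let $V_l$ be the space that Lemma \ref{lDrop} assigns to the element
$h_lc$.

Next we choose $v_l\in V_l$ and $N_l$ in the opposite order,
$l=s,\dots,1$, starting from $N_{s+1}=0$. Given $v_{l+1},\dots,v_s$ and
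$N_{l+1}$, put
$$u_l=h_l(u+cv_{l+1}+\dots+cv_s),\qquad
N_l=N_{l+1}+A(u_l+h_lc\,v_l),$$
where $v_l$ is chosen as follows. If $N_{l+1}=M$, take $v_l=0$. Otherwise
Lemma \ref{lDrop} gives $v_l\in V_l$ for which
$\Kdim M/N_l<\Kdim M/N_{l+1}$.

Finally let $v=v_1+\dots+v_s$. By (\ref{eH}), the element $h_lc$ annihilates
$v_1,\dots,v_{l-1}$. Therefore
$$h_l(u+cv)=u_l+h_lc\,v_l\qquad(l=1,\dots,s).$$
These elements generate $N_1$, so $N_1\subset A(u+cv)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tCyclic}]
We may assume that $M\ne0$. Apply Proposition \ref{pMany} with
$s=\Kdim M+1$. If $N_1$ were proper, the dimension would drop at each of the
$s$ steps, giving $\Kdim M/N_1\le-1$. This is absurd, so $N_1=M$.
\end{proof}

\noindent{\bf Example.} Let $M=k[x]^3$ over $A_1$, with standard basis
$e_1,e_2,e_3$, and let $c=1$, $u=0$. In Lemma \ref{lTriangular} we can take
$b_j=x^{j-1}e_j$ and $r_j=\p^{j-1}$. Then
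$y(\lambda)=(\lambda^3,\lambda^2x,\lambda x^2)$ generates $M$ for every
$\lambda\neq0$. For $\lambda=1$ this is, up to the order of the coordinates,
the generator computed in \cite[Section 4]{leykin}.

\section{Ideals are 2-generated}

We first prove the general theorem and then turn to computations in $A_n$.

\begin{theorem}\label{tTwo}
Let $A$ be a simple left Noetherian ring with infinite center and with
$\Kdim A\le\omega$.
\begin{enumerate}
\item Every finitely generated torsion $A$-module is cyclic.
\item For every regular $d\in A$ there is $f\in A$ with $A=Ad+Adf$.
\item For all $a,b,c\in A$ there are $f,g\in A$ such that
$$Aa+Ab+Ac=A(a+fc)+A(b+gc).$$
If $a$ is regular, one can take $f=0$.
\item Every left ideal of $A$ is generated by two elements. If it contains a
regular element, that element can be taken as one of the two.
\end{enumerate}
\end{theorem}

\subsection{Simple Noetherian rings}

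For a domain the following lemma is trivial, since it only asks for
$a+fc\ne0$ when $c\neq0$.

\begin{lemma}\label{lEssential}
Let $A$ be simple and left Noetherian, and let $a,c\in A$. There is $f\in A$
such that $A(a+fc)\cap Ac$ is essential in $Ac$. If $a$ is regular, one can
take $f=0$.
\end{lemma}
\begin{proof}
By (G3) we can choose $f$ so that $y=a+fc$ has minimal annihilator among the
elements of $a+Ac$. For regular $a$ we choose $f=0$.

Suppose that $Ay\cap Az=0$ for some $0\ne z\in Ac$. Then $Ay$ is not
essential in $A$, so $\ann(y)\neq0$ by (G1) and (G2). As $A$ is simple, there
is $h\in A$ with $\ann(y)\,hz\ne0$. Since the sum $Ay+Az$ is direct,
$$\ann(y+hz)=\ann(y)\cap\ann(hz)\subsetneq\ann(y).$$
But $y+hz\in a+Ac$, which contradicts the choice of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tTwo}]
(1) Let $M$ be a finitely generated torsion module. By (G1), some regular $d$
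annihilates a finite generating set of $M$. So $M$ is a quotient of
$(A/Ad)^p$ for some $p$. Right multiplication by $d$ is an injective
endomorphism of the left module $A$, and Lemma \ref{lEndo} gives
$$\Kdim M\le\Kdim A/Ad<\Kdim A\le\omega .$$
Thus Theorem \ref{tCyclic} applies to every finitely generated torsion module.

(2) The module $A/Ad$ is torsion by (G1). Apply Theorem \ref{tCyclic} to it
with $u=0$ and $c=d$, and let $f\in A$ represent $v$.

(3) We may assume that $c\ne0$. Take $y=a+fc$ as in Lemma \ref{lEssential}.
Then $y\ne0$, and the module
$$M=(Ay+Ac)/Ay\cong Ac/(Ay\cap Ac)$$
is torsion. There is $0\ne r\in A$ with $rb\in Ay$. This is clear if
$\ann(b)\neq0$, and otherwise $Ab$ is essential and so meets $Ay$.

Every element of $M$ is the class of $gc$ for some $g\in A$. So Theorem
\ref{tCyclic}, applied to $u=0$ and the nonzero element $r$, gives $g$ such
that the class of $rgc$ generates $M$. The left ideal $J=Ay+A(b+gc)$ contains
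$$r(b+gc)-rb=rgc.$$
Hence $J$ contains $c$, and then also $a$ and $b$. The reverse inclusion is
obvious.

(4) Apply (3) repeatedly to a finite generating set. If a regular element of
the ideal is given, include it in the set and use it as $a$ at every step.
\end{proof}

Part (3), applied when $Aa+Ab+Ac=A$, shows that $A$ has stable rank at most
$2$. The theorem also gives the corresponding statements for right modules,
by passing to the opposite ring.

\begin{corollary}\label{cExamples}
The conclusions of Theorem \ref{tTwo} hold for the following rings.
\begin{enumerate}
\item Every simple algebra over an infinite field that has an
$\mathbb N$-filtration whose associated graded ring is left Noetherian of
finite Krull dimension.
\item The rings $k[[x_1,\dots,x_n]]\langle\p_1,\dots,\p_n\rangle$, where
${\rm char}\,k=0$, and
$\mathbb C\{x_1,\dots,x_n\}\langle\p_1,\dots,\p_n\rangle$ of differential
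operators with formal or convergent power series coefficients.
\end{enumerate}
\end{corollary}
\begin{proof}
If the associated graded ring is left Noetherian, then so is the filtered
ring, and its Krull dimension is at most that of the graded ring
\cite[Sections 1.6 and 6.5]{mr}. This gives (1).

For the rings in (2), the order filtration has a commutative Noetherian
graded ring of dimension $2n$. These rings are simple: commutators with the
$x_i$ take a nonzero operator to a nonzero power series, and commutators with
the $\p_i$ take that series to a unit.
\end{proof}

The first class contains the rings of differential operators on smooth
irreducible affine varieties in characteristic $0$. It also contains all
simple factor rings of enveloping algebras of finite-dimensional Lie algebras
over infinite fields. The formal case of (2) answers the question with which
\cite{caro} opens.

\subsection{An algorithm for $A_n$}

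Now let $A=A_n$. We treat ideals and torsion modules together.

\begin{theorem}\label{tAlg}
Let $w_1,\dots,w_p,a_1,\dots,a_m\in A_n^{\ell}$ be vectors whose entries have
degree at most $\de$, where $\de\ge1$. Let $N=\sum_jA_nw_j$, and assume that
$A_n^\ell/N$ is torsion. Put
$$L=2n4^n\ell\de .$$
Then there are $f_1,\dots,f_m\in B_L$ with integer coefficients such that
$b=\sum_if_ia_i$ satisfies
\begin{equation}\label{eCert}
a_i\in B_{2L}\,b+\sum_jB_{3L}\,w_j\qquad(i=1,\dots,m).
\end{equation}
In particular, $N+A_nb=N+\sum_iA_na_i$.

For fixed $n$, a deterministic algorithm finds the $f_i$ and the expressions
(\ref{eCert}) with a number of operations in $k$ that is polynomial in
$m,p,\ell,\de$. For $k=\mathbb Q$ its bit complexity is polynomial in these
numbers and the bit length of the input coefficients.
\end{theorem}

Two special cases give effective forms of Stafford's theorems.
\begin{itemize}
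\item Take $\ell=p=1$ and $w_1=a_0\ne0$. The module $A_n/A_na_0$ is torsion
because $A_n$ is an Ore domain. So the left ideal generated by
$a_0,\dots,a_m$ equals $A_na_0+A_nb$.
\item Take for $a_1,\dots,a_m$ the standard basis of $A_n^\ell$. Then $b$ is
a cyclic generator of the torsion module $A_n^\ell/N$, with entries of degree
at most $L$. This includes all holonomic modules.
\end{itemize}

The algorithm works in the finite-dimensional spaces
$$V=\sum_iB_La_i,\qquad E=(B_{2L+\de})^{\ell}\Big/\sum_jB_{2L}w_j .$$
Each $v\in V$ defines a $k$-linear map
$$T_v\colon B_L\to E,\qquad r\mapsto rv,$$
and $T_v$ depends linearly on $v$. The value of $L$ is chosen so that none of
these maps is injective.

\begin{lemma}\label{lCount}
We have $\dim E<\beta(L)$.
\end{lemma}
\begin{proof}
Since $A_n^\ell/N$ is torsion, the $w_j$ span an $\ell$-dimensional space
over the quotient skew field of $A_n$. So $\ell$ of them are left linearly
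independent over $A_n$, and $\dim\sum_jB_{2L}w_j\ge\ell\beta(2L)$. The
function $\gamma(j)=\beta(j)-\beta(j-1)=\binom{j+2n-1}{2n-1}$ is increasing,
hence
$$\dim E\le\ell\bigl(\beta(2L+\de)-\beta(2L)\bigr)
\le\ell\de\,\gamma(2L+\de).$$
Using $\de/L\le1/(8n)$, we get
$$\frac{\gamma(2L+\de)}{\gamma(L)}
=\prod_{i=1}^{2n-1}\frac{2L+\de+i}{L+i}
\le 2^{2n-1}\Bigl(1+\frac1{16n}\Bigr)^{2n-1}<4^n .$$
Therefore
$$\dim E<4^n\ell\de\,\gamma(L)=\frac L{2n}\,\gamma(L)
<\frac{L+2n}{2n}\,\gamma(L)=\beta(L).$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{tAlg}]
The algorithm is as follows.
\begin{enumerate}
\item Set $b:=0$ and $f_i:=0$ for all $i$.
\item Search for an index $i$, a standard monomial $\mu\in B_L$ and an integer
$\lambda$ with $1\le\lambda\le\beta(L)$ such that
$$\rank T_{b+\lambda\mu a_i}>\rank T_b .$$
\item If such a triple exists, set $b:=b+\lambda\mu a_i$ and
$f_i:=f_i+\lambda\mu$, and return to step 2. Otherwise stop.
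\end{enumerate}
By Lemma \ref{lCount} all ranks are less than $\beta(L)$. So step 2 is run
at most $\beta(L)$ times.

Consider the final $b$. The $\beta(L)$ values of $\lambda$ are distinct and
nonzero in $k$, and their number exceeds $\rank T_b$. Lemma \ref{lRank}
therefore shows that
$$T_v(\ker T_b)\subset\im T_b$$
for every $v=\mu a_i$. By linearity this holds for all $v\in V$. By Lemma
\ref{lCount} there is $0\neq r\in\ker T_b$, and the inclusion above says that
$$ rB_La_i\ \subset\ B_Lb+\sum_jB_{2L}w_j\qquad(i=1,\dots,m).$$
Multiply this on the left by $B_L$. Since $1\in B_LrB_L$ by Lemma
\ref{lComm}, we obtain (\ref{eCert}).

It remains to count operations. The search compares at most $m\beta(L)^3$
ranks. Each is found from
$$\rank T_v=\dim\Bigl(B_Lv+\sum_jB_{2L}w_j\Bigr)-\dim\sum_jB_{2L}w_j,$$
that is, from matrices with at most $(p+1)\beta(2L)$ rows and
$\ell\beta(2L+\de)$ columns. The expressions (\ref{eCert}) are found by
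solving linear systems with at most $(p+1)\beta(3L)$ unknowns and
$\ell\beta(3L+\de)$ equations. For fixed $n$ we have
$\beta(3L+\de)=O((\ell\de)^{2n})$, which gives the bound on operations in $k$.

The coefficients of the $f_i$ are always integers between $0$ and
$\beta(L)^2$. The structure constants of $A_n$ that occur have polynomial bit
length, by the formula
$\p^sx^e=\sum_jj!\binom sj\binom ejx^{e-j}\p^{s-j}$ in each variable. So over
$\mathbb Q$ all the matrices have entries of polynomial bit length. Ranks and
solutions of linear systems over $\mathbb Q$ can be computed in polynomial
time \cite{edmonds}, and this finishes the proof.
\end{proof}

\subsection{The degree must be linear}

For ideals and fixed $n$, the bound on the multipliers in Theorem \ref{tAlg}
has the right order of growth.

\begin{proposition}\label{pLower}
Let $n,e\ge1$ and $\de=3e$. There are $a_0\neq0,a_1,\dots,a_m\in B_\de$ with
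the following property. Whenever $a_0$ and $b=\sum_{i\ge1}f_ia_i$ generate
the left ideal $I=\sum_{i\ge0}A_na_i$, some $f_i$ has degree at least $\de/3$.
\end{proposition}
\begin{proof}
Let $W\subset k[x_1,\dots,x_n]$ be the space of polynomials of degree at most
$e$. Put $\theta=\sum_ix_i\p_i$ and $\pi=\prod_{j=1}^e(1-\theta/j)$. The
operator $\pi$ has degree $2e$ and sends each $w\in W$ to the constant $w(0)$.
Take $a_0=\p_1^{e+1}$, and take for the other generators the operators
$a_\alpha=\pi\p^\alpha$ with $|\alpha|\le e$. All of them lie in $B_{3e}$.
For $w\in W$ we have $a_0\cdot w=0$ and
$a_\alpha\cdot w=(\p^\alpha w)(0)$. So no nonzero element of $W$ is
annihilated by $I$.

If $I=A_na_0+A_nb$ with $b=\sum f_\alpha a_\alpha$, it follows that the map
$$w\ \mapsto\ b\cdot w=\sum_\alpha(\p^\alpha w)(0)\,(f_\alpha\cdot1)$$
is injective on $W$. If every $f_\alpha$ had degree less than $e$, its image
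would consist of polynomials of degree less than $e$. These form a space of
smaller dimension than $W$, a contradiction.
\end{proof}

\section{Conclusion}

The closest earlier result is that of Albert, Moser and Philipp \cite{amp}.
They prove the right-handed form of Theorem \ref{tTwo}(2) for $A_n$, and they
deduce that torsion $A_n$-modules are cyclic. They also state generalizations
to differential operators on smooth affine varieties and to simple filtered
algebras, so Corollary \ref{cExamples} overlaps with their work. Their proof
for $A_n$ uses characteristic varieties and Gabber's involutivity theorem.
Theorems \ref{tCyclic} and \ref{tTwo} need no filtration, no finite
generation over the center, and no assumption on the characteristic. On the
other hand, their multiplier for the equation in Theorem \ref{tTwo}(2) is
explicit: it is a power of a linear form, of degree $\deg d$. For that
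equation it is better than the one given by Theorem \ref{tAlg}.

Playing annihilators against simplicity, as in Lemma \ref{lTriangular}, is
Stafford's device; compare \cite{faithful} and \cite[Lemma 4]{leykin}. The
general bound of \cite{faithful} allows one generator for each drop in Krull
dimension. What we add is Lemma \ref{lDrop}, whose uniformity lets one
generator perform all the drops.

The algorithms of Hillebrand and Schmale \cite{schmale}, Leykin \cite{leykin}
and Quadrat and Robertz \cite{quadrat} rest on Stafford's argument and on
Gr\"obner bases. We are not aware of a polynomial bound on their running
time. The search in Theorem \ref{tAlg} is the familiar greedy method for
raising the rank in a linear space of matrices, as in \cite{bjp}. We have
not implemented it. Its constants are large, and we do not know whether the
factor $4^n$ in the degree bound is necessary.

\smallskip
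Two hypotheses separate Theorem \ref{tTwo} from the full conjecture. The
center must be infinite so that $\lambda$ in Lemma \ref{lDrop} can avoid
finitely many eigenvalues. The Krull dimension is restricted because the
number $s$ in Proposition \ref{pMany} is fixed before the first drop is made.
We have not been able to remove either hypothesis.

The method does give a bound beyond $\omega$. If $M$ is a Noetherian torsion
module and $\Kdim M=\omega j+e$ with $j,e$ finite, then Proposition
\ref{pMany} with $s=e+1$ gives $y\in M$ with $\Kdim M/Ay<\omega j$. By
induction, such a module is generated by $j+1$ elements. Now let $A$ be simple
and left Noetherian, with infinite center and $\Kdim A\le\omega m$ for a
positive integer $m$. An essential left ideal $I$ contains a regular element
$a$, and $I/Aa$ is torsion of dimension less than $\omega m$. So $I$ is
generated by $m+1$ elements. Every left ideal is a direct summand of an
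essential one, so the same bound holds for all left ideals of $A$.

\end{document}
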